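\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Proba}{\mathbb{P}}
\newcommand{\Expect}{\mathbb{E}}
\newcommand{\One}{\mathbf{1}}
\DeclareMathOperator{\tower}{tower}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\inv}{inv}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\title{Finitely dependent Markov chains are block factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every stationary, finitely dependent Markov chain with finitely many states is a block factor of an i.i.d.\ process. This settles the Markov case of the block factor problem of Ibragimov \& Linnik. It follows from a criterion under which a finitely dependent process can be sampled exactly, by a randomised rule of bounded range, from any one point of its support. The criterion also covers the $1$-dependent Mallows $q$-colourings of $\Z$, for all $q\ge5$. Hence these colourings are finitary factors whose coding radius has a tower tail. This is optimal and answers a question of Holroyd. They are also bounded-range randomised functions of any other proper colouring, which gives a reduction whose existence was questioned by Flin, Li \& Suomela. The proof makes the failures of a local construction a Bernoulli product field and cancels them by inclusion-exclusion.
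\end{abstract}

\paragraph{Keywords:} finite dependence, block factor, Markov chain, finitary factor, proper colouring, stochastic domination, signed measure.

\paragraph{MSC 2020:} 60G10 (primary), 60J10, 37A50, 60E15, 05C15.

\tableofcontents

\section{Introduction}
\label{sec:introduction}

A block factor of an i.i.d.\ process is stationary and finitely dependent. The question of the converse goes back to Ibragimov \& Linnik \cite{IL}. Aaronson, Gilat, Keane \& de Valk \cite{AGKV} found $1$-dependent processes which are not $2$-block factors. Burton, Goulet \& Meester \cite{BGM} found a $1$-dependent hidden Markov process which is not a block factor of any length. For Markov chains less is known. Aaronson, Gilat \& Keane \cite{AGK} showed that $1$-dependent chains with at most four states are $2$-block factors, and that this fails with five states. Further chains which are not $2$-block factors are in \cite{BGM,Matus}. These results leave open whether longer blocks always suffice, and we know of no earlier answer.

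The most natural finitely dependent processes which are not block factors are the proper colourings of Holroyd \& Liggett \cite{HL}. Here one asks how close to a block factor they can be. Holroyd \cite{Hol17} wrote one of them as a finitary factor, and Spinka \cite{Spinka} did so for all stationary finitely dependent processes. Holroyd, Hutchcroft \& Levy \cite{HHL} obtained an exponential tail of the coding radius for their Mallows colourings. Without finite dependence the optimal tail is the reciprocal of a tower function, by Holroyd, Schramm \& Wilson \cite{HSW}. Holroyd \cite[question 3]{Hol23} asked whether a finitely dependent colouring can have any tail lighter than exponential.

We solve both problems with one construction. Its idea comes from Temmel's work on stochastic domination \cite{Temmel}, which builds on Liggett, Schonmann \& Stacey \cite{LSS} and Antal \& Pisztora \cite{AP}. There, configurations which the dependence structure does not control are attributed to an auxiliary Bernoulli product field. Whether domination holds is decided by the positivity of a signed measure defined by inclusion-exclusion, namely Shearer's measure \cite{Shearer}. We use these two devices, though not the theorems of \cite{Temmel}.

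In our setting the uncontrolled configurations are those where a block factor fails to cut $\Z$ into pieces of bounded length. By Ramsey's theorem such failures are unavoidable. We arrange that they form exactly a Bernoulli product field, and near them we output a prescribed sequence. Inclusion-exclusion then dictates a signed law for the remaining sites, under which the failures leave no trace on average. If the failures are sparse, then this law is positive and can be sampled with bounded range.

Section \ref{sec:setup} states the problem and section \ref{sec:primer} recalls the Mallows colourings. The results are in section \ref{sec:results}. Section \ref{sec:proofs} proves the general criterion and the Markov case. Section \ref{sec:mallows} verifies the criterion for the Mallows colourings.

\section{Setup and problem statement}
\label{sec:setup}

Let $X:=(X_i)_{i\in\Z}$ be a stationary process with values in a finite ordered alphabet $\Sigma$. For a word $x\in\Sigma^n$ write $\mu(x):=\Proba(X_1\dotsm X_n=x)$. We discard letters of probability $0$. The process is \emph{$k$-dependent} iff, for all words $x,y$ and all $n\ge k$,
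\begin{equation}\label{eq:dependence}
	\sum_{g\in\Sigma^n}\mu(xgy)=\mu(x)\mu(y)\,.
\end{equation}
It is \emph{finitely dependent} iff this holds for some $k$. We always take $k\ge1$. A finite or infinite word is \emph{admissible} iff $\mu(ab)>0$ for each pair $ab$ of consecutive letters in it. Let $\Omega\subseteq\Sigma^\Z$ be the set of admissible sequences. By \eqref{eq:dependence}, any two letters can be joined admissibly by a word of length $k$.

Let $U:=(U_i)_{i\in\Z}$ be i.i.d.\ uniform on $[0,1]$. The process $X$ is a \emph{block factor} iff it has the law of $(f(U_{i-r},\dotsc,U_{i+r}))_{i\in\Z}$, for some $r$ and some measurable $f$. It is a \emph{finitary factor} iff it has the law of a measurable, shift-equivariant function of $U$ whose value at $0$ is almost surely determined by $U_{-R},\dotsc,U_R$, for a finite random $R$. The least such $R$ is the \emph{coding radius}. The definitions on $\Z^d$ are analogous. We write $\tower(r)$ for the $\lfloor r\rfloor$-fold iterated exponential of $1$.

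\begin{Def}\label{def:generated}
The process $X$ is \emph{locally generated} iff there are $r\in\N$ and a measurable $f$ such that, for every $c\in\Omega$, the process
\begin{equation}\label{eq:generated}
	Y_i:=f\bigl((c_{i+j},U_{i+j})_{|j|\le r}\bigr)\,,\qquad i\in\Z\,,
\end{equation}
has the law of $X$.
\end{Def}

A locally generated process is thus as easy to produce as the easiest point of $\Omega$. We ask which processes are locally generated. Our sufficient condition is that $X$ can be sampled locally, with some noise, once $\Z$ has been cut into blocks and gaps.

\begin{Def}\label{def:splits}
A $k$-dependent process, whose admissible words all have positive probability, \emph{splits} iff the following exist: a length $\ell$, a strictly positive probability measure $\lambda$ on a countable set $\Xi$, a map $w:\Xi\to\Sigma^\ell$ and, for each $n\ge k$, a probability kernel $K_n$ from $\Xi^2$ to $\Sigma^n$. They have to satisfy two conditions.
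\begin{itemize}
\item[(S1)] Let $s\ge1$ and $n_1,\dotsc,n_{s-1}\ge k$. Draw \emph{hidden variables} $\xi_1,\dotsc,\xi_s$ independently from $\lambda$. Given these, draw \emph{gap words} $g_j$ independently from $K_{n_j}(\cdot|\xi_j,\xi_{j+1})$. Then $w(\xi_1)g_1w(\xi_2)\dotsm g_{s-1}w(\xi_s)$ has law $\mu$.
\item[(S2)] For each $n\ge k$, the infimum of $K_n(g|\xi,\xi')$ over all $(\xi,g,\xi')$ with $w(\xi)\,g\,w(\xi')$ admissible is positive.
\end{itemize}
\end{Def}

\section{A primer on Mallows colourings}
\label{sec:primer}

A word is \emph{proper} iff consecutive letters differ. Let $q\ge5$ and $\Sigma:=\{1,\dotsc,q\}$. Let $t\in(0,2/5)$ solve $qt=(1+t)^2$, and write $[j]:=(1-t^j)/(1-t)$. Regard a permutation $\sigma$ of $\{1,\dotsc,n\}$ as the arrival times of the letters of $x\in\Sigma^n$. It is a \emph{proper building} of $x$ iff, at every time, the subword of the letters present is proper. Let $B(x)$ be the sum of $t^{\inv(\sigma)}$ over all proper buildings of $x$, where $\inv$ counts inversions.

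\begin{Thm}[\cite{HHL}]\label{thm:HHL}
The numbers
\begin{equation}\label{eq:mallows}
	\mu(x):=B(x)\Big/\prod_{j=1}^n\bigl(q[j]-[2][j-1]\bigr)\,,\qquad x\in\Sigma^n\,,
\end{equation}
are the word probabilities of a stationary, $1$-dependent process.
\end{Thm}

This is the \emph{Mallows $q$-colouring}. Its admissible words are the proper ones, and all of them have positive probability. The limiting case $q=4$, $t=1$ is the colouring of \cite{HL}.

It is convenient to replace permutations by \emph{heights} $h\in\N_0^n$. Call $h$ \emph{valid} for $x$ iff every letter differs from both of the following, where they exist: the nearest letter to its left of smaller or equal height, and the nearest letter to its right of strictly smaller height. The \emph{weight} of $h$ is $t^{h_1+\dotsb+h_n}$. Let $W(x)$ be the total weight of the valid heights.

\begin{Lem}\label{lem:heights}
Let $\gamma:=t(1-t)/(1+t)$. For $x\in\Sigma^n$ we have
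\begin{equation}\label{eq:heights}
	\mu(x)=\gamma^n\,\frac{1-t}{1-t^{n+1}}\,W(x)\,.
\end{equation}
\end{Lem}

\begin{proof}
Extend $B$ and $W$ to words flanked by two boundary letters $a,b$, which may be absent. They arrive before, and are lower than, all letters of $x$, and they are not compared with each other. Both $W$ and $B/\prod_{j=1}^n(1-t^j)$ equal $1$ on the empty word and satisfy
\begin{equation*}
	f(a|x|b)=\frac1{1-t^n}\sum_{i:\,x_i\notin\{a,b\}}t^{i-1}f(a|x_{<i}|x_i)\,f(x_i|x_{>i}|b)\,.
\end{equation*}
For $B$, let $i$ be the first arrival. It takes part in $i-1$ inversions, and the shuffles of the two sides contribute the $t$-binomial coefficient $\binom{n-1}{i-1}_t$. For $W$, let $i$ be the leftmost minimum, of height $m$. Subtract $m+1$ to its left and $m$ elsewhere, which gives a factor $t^{mn+i-1}$, and sum over $m$. Hence $B(x)=W(x)\prod_{j=1}^n(1-t^j)$. Conclude with $q[j]-[2][j-1]=(1+1/t)[j+1]$.
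\end{proof}

\section{Main results and discussion}
\label{sec:results}

The answer to the block factor problem for Markov chains is positive.

\begin{Thm}\label{thm:markov}
Every stationary, finitely dependent Markov chain with finitely many states is a block factor.
\end{Thm}

By recoding, the same holds for Markov chains of any finite order. The theorem fails for hidden Markov processes \cite{BGM}. For $k$-dependent chains one cannot always take blocks of length $k+1$ \cite{AGK}. Our block length depends on the chain, and we do not optimise it. In section \ref{sec:markov} we deduce theorem \ref{thm:markov} from

\begin{Thm}\label{thm:general}
Every process which splits is locally generated.
\end{Thm}

The proof also yields a domination statement. The set of sites where $Y$ from \eqref{eq:generated} agrees with $c$ contains a non-trivial Bernoulli product field, and the monotone coupling has bounded range.

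The Mallows colourings are not even hidden Markov \cite{HL}. Nevertheless we have

\begin{Thm}\label{thm:mallows}
For every $q\ge5$, the Mallows $q$-colouring splits. Hence it is locally generated.
\end{Thm}

Our estimates do not cover the critical case $q=4$, and we make no claim about it.

\subsection{Consequences for colourings}
\label{sec:consequences}

We use the following result of \cite{HSW}. Some proper $3$-colouring of $\Z$ is a finitary factor with $\Proba(R>r)\le1/\tower(ar)$, for a constant $a>0$ and all large $r$. Conversely, every finitary factor which is a proper colouring of $\Z^d$ with finitely many colours has $\Proba(R>r)\ge1/\tower(a'r)$, for a constant $a'$ and all large $r$.

\begin{Cor}\label{cor:tower}
For $q\ge5$, the Mallows $q$-colouring is a finitary factor with
\begin{equation}\label{eq:tower}
	\Proba(R>r)\le1/\tower(br)
\end{equation}
for a constant $b>0$ and all large $r$. For every $d$, some $1$-dependent proper $5^d$-colouring of $\Z^d$ is a finitary factor satisfying \eqref{eq:tower}. These tails are optimal up to the value of $b$.
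\end{Cor}

\begin{proof}
Let $r_0$ be the range in \eqref{eq:generated}. Take for $c$ the above $3$-colouring, built from variables independent of $U$. A union bound gives $\Proba(R>r)\le(2r_0+1)/\tower(a(r-r_0))$, which implies \eqref{eq:tower}. On $\Z^d$ follow \cite{HL}: colour all axis-parallel lines independently, and give each site the $d$-tuple of its colours.
\end{proof}

This answers \cite[question 3]{Hol23} and improves the exponential tail of \cite{HHL} for the same processes.

\begin{Cor}\label{cor:reduction}
Let $q\ge5$ and $q'\ge2$. There is a randomised, shift-equivariant rule of bounded range which turns every proper $q'$-colouring of $\Z$ into an exact sample of the Mallows $q$-colouring.
\end{Cor}

\begin{proof}
Remove the colours above $q$ one after the other, replacing each occurrence by the least colour absent from its two neighbours. Then apply theorem \ref{thm:mallows}.
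\end{proof}

Flin, Li \& Suomela recently built a new $1$-dependent colouring as the basis of a distributed quantum algorithm. In \cite[problem 4]{FLS} they ask to prove or disprove that there is no randomised reduction of constant locality, in either direction, between it and the earlier $1$-dependent colourings, including those of \cite{HHL}. On $\Z$, corollary \ref{cor:reduction} disproves this for every Mallows colouring with $q\ge5$.

\section{Proofs}
\label{sec:proofs}

We prove theorem \ref{thm:general} in three steps. Section \ref{sec:failures} cuts $\Z$ into bounded pieces away from a Bernoulli product field $F$. Section \ref{sec:cancellation} defines signed laws $\nu^F$ with average $\mu$. Section \ref{sec:sampling} samples $\nu^F$ with bounded range.

\subsection{Tools for signed measures}
\label{sec:tools}

The following lemma realises a small signed correction to a product by small random fluctuations of the two factors. The sampling of a single term is as in Maurey's empirical method.

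\begin{Lem}\label{lem:pair}
Let $a,a_1,a_2,\dotsc$ lie in one normed space and $b,b_1,b_2,\dotsc$ in another, with $\sum_i\|a_i\|\|b_i\|\le\delta^2$. There is a random pair $(\phi,\psi)$, with countably many values, such that
\begin{equation}\label{eq:pair}
	\|\phi-a\|\le\delta\,,\qquad\|\psi-b\|\le\delta\,,\qquad
	\Expect[\phi\otimes\psi]=a\otimes b+\sum_i a_i\otimes b_i\,.
\end{equation}
Moreover, $\phi-a$ is a multiple of some $a_i$ and $\psi-b$ is a multiple of some $b_i$.
\end{Lem}

\begin{proof}
Let $s:=\sum_i\|a_i\|\|b_i\|$, which we may assume positive. Choose $i$ with probability $\|a_i\|\|b_i\|/s$ and, independently, a fair sign $\sigma$. Set $\phi:=a+\sigma\sqrt s\,a_i/\|a_i\|$ and $\psi:=b+\sigma\sqrt s\,b_i/\|b_i\|$.
\end{proof}

Signed measures on a countable set carry the $\ell^1$-norm. For such a measure $\tau$ let $\diag\tau:=\sum_\zeta\tau(\zeta)\,\delta_\zeta\otimes\delta_\zeta$. If $\tau$ has mass $1$, then
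\begin{equation}\label{eq:diag}
	\diag\tau=\tau\otimes\tau+\sum_\zeta\tau(\zeta)\,(\delta_\zeta-\tau)\otimes(\delta_\zeta-\tau)\,.
\end{equation}

\subsection{A product field of failures}
\label{sec:failures}

Fix a process which splits, and fix $c\in\Omega$. A \emph{window} is an interval of $Q:=3\ell+12k$ sites, divided into three blocks of length $\ell$ separated by two gaps of length $6k$. Its middle block is its \emph{core}. Let $L:=Q+6k$. For a large integer $m$ set
\begin{equation}\label{eq:theta}
	\eta:=\frac Lm\,,\qquad\theta:=\frac\eta{1-\eta}\,.
\end{equation}
We choose $m$ last. Constants in $O(\cdot)$ depend only on the process and its splitting. For $T\subseteq\Z$ let $T^+:=T+\{0,\dotsc,k-1\}$.

Let $V:=(V_i)_{i\in\Z}$ be i.i.d.\ uniform labels in $\{1,\dotsc,m\}$. Enlarge $\{V_{i+1},\dotsc,V_{i+L}\}$ by the least unused labels to a set $S_i$ of exactly $L$ labels. The \emph{failures} are
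\begin{equation}\label{eq:failures}
	F:=\{i:V_i\in S_i\}\,.
\end{equation}

\begin{Lem}\label{lem:net}
The set $F$ is a Bernoulli product field with parameter $\eta$. A shift-equivariant function of $V$ of bounded range selects windows with the following properties. Extended by $3k$ sites on each side, they are pairwise disjoint and miss $F^+$. Every interval which misses $F^+$ and all their cores has at most $3L$ sites.
\end{Lem}

\begin{proof}
The labels to the right of $i$ determine $F$ to the right of $i$. Given these labels, $i\in F$ has probability $\eta$. This proves the first claim. It is the sequential coupling of Russo \cite{Russo}, made explicit.

Call $p$ \emph{eligible} iff the $L$ sites of $[p-3k,p+Q+3k)$ miss $F^+$. Eligible sites are not failures, so two of them at distance less than $L$ have different labels. Go through the labels $1,\dotsc,m$ in turn. Select each eligible site with the current label, unless a site at distance less than $L$ has already been selected. This rule has bounded range. Take the windows $[p,p+Q)$ of the selected sites $p$.

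Among $2L+1$ consecutive sites outside $F^+$ the middle one is eligible, so one of them is selected. Hence $3L+1$ consecutive sites outside $F^+$ contain a core.
\end{proof}

The maximal intervals missing $F^+$ and all selected cores are the \emph{holes}.

\subsection{Cancelling the failures}
\label{sec:cancellation}

For $x\in\Omega$ and $T\subseteq\Z$ we define $y:=\Phi(x,T)\in\Omega$, which is $x$ overwritten by $c$ near $T$. On $T^+$ set $y:=c$. Let $J$ be a component of $\Z\setminus T^+$. An end of $J$ is \emph{faulty} iff the letter of $x$ there and the adjacent letter of $c$ form an inadmissible pair.
\begin{itemize}
\item If no end is faulty, then $y_J:=x_J$.
\item If an end is faulty and $|J|\le2k$, then $y_J:=c_J$.
\item Otherwise start from $x_J$. At each faulty end replace the $k$ outermost letters by the lexicographically first word which joins the two adjacent letters admissibly.
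\end{itemize}
Clearly $\Phi(x,\emptyset)=x$. We also have
\begin{equation}\label{eq:local}
	\begin{gathered}
	y_i\text{ is determined by $c$, $x$ and $T$ on }[i-3k,i+3k]\,,\\
	\text{and $y_i=x_i$ if $T$ misses this interval.}
	\end{gathered}
\end{equation}

Fix $F$. Let each site outside $F$ be \emph{marked} with weight $-\theta$ and \emph{unmarked} with weight $1+\theta$. Take the product of these weights over the sites, independently of $X$. Let $T$ consist of $F$ and the marked sites, and let $\nu^F$ be the resulting signed law of $\Phi(X,T)$. We only evaluate $\nu^F$ on cylinder sets. By \eqref{eq:local} this involves finitely many marks. As the weights at each site sum to $1$, the remaining marks do not matter.

\begin{Lem}\label{lem:cancel}
On cylinder sets, $\Expect[\nu^F]$ is the law of $X$. Moreover, $\nu^F$ is the product of the point mass at $c$ on $F^+$ and of its marginals $\nu_J$ on the components $J$ of $\Z\setminus F^+$.
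\end{Lem}

\begin{proof}
As $F$ is a product field, the averaged weights of $T$ still form a product. A site lies in $T$ with weight $\eta-(1-\eta)\theta=0$, so only $T=\emptyset$ contributes.

The restriction of $\Phi(X,T)$ to $J$ depends only on $X_J$ and on the marks at those $i$ for which $[i,i+k)$ meets $J$. Distinct components are separated by at least $k$ sites. Hence they use disjoint sets of marks, and the $X_J$ are independent.
\end{proof}

Almost surely all components are finite. Fix one of them, $J$. It consists of holes $G_0,\dotsc,G_s$ alternating with cores $I_1,\dotsc,I_s$, where $s\ge0$. Given words on the cores, a word on a hole \emph{fits} iff it is admissible together with the two adjacent letters. At the ends of $J$ these letters are taken from $c$.

\begin{Prop}\label{prop:chain}
There is an $\varepsilon>0$, depending only on the process and its splitting, such that the following holds for small $\theta$. There are a countable set $\mathcal Z\supseteq\Xi$, extensions $w_j$ of $w$ to $\mathcal Z$ with admissible values, a signed measure $\rho$ on $\mathcal Z$ of mass $1$ with $\|\rho-\lambda\|=O(\theta)$, and signed kernels $H_j$, such that
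\begin{equation}\label{eq:chain}
	\nu_J(g_0v_1g_1\dotsm v_sg_s)
	=\sum_{\substack{\zeta_1,\dotsc,\zeta_s\\ w_j(\zeta_j)=v_j}}\ \prod_{j=1}^s\rho(\zeta_j)\prod_{j=0}^sH_j(g_j|\zeta_j,\zeta_{j+1})\,.
\end{equation}
Here $\zeta_0$ and $\zeta_{s+1}$ are dummy arguments, regarded as elements of $\Xi$. Furthermore:
\begin{itemize}
\item[(a)] $H_j(\cdot|\zeta,\zeta')$ has mass $1$ and norm at most $2$, and it is supported on the words which fit.
\item[(b)] If $\zeta,\zeta'\in\Xi$ and $g$ fits, then $H_j(g|\zeta,\zeta')\ge\varepsilon$.
\item[(c)] $w_j$ and $H_j$ are determined, shift-equivariantly, by $c$, $F$ and the windows within bounded distance of $I_j$ and $G_j$, respectively.
\end{itemize}
\end{Prop}

\begin{proof}
Let $s\ge1$. Generate $X_J$ by (S1), using the three blocks of each window and two auxiliary blocks immediately outside $J$. All gaps have at least $k$ sites, by lemma \ref{lem:net}.

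If the $j$-th window contains no marked site, let $\zeta_j\in\Xi$ be the hidden variable of its core. Otherwise let $\zeta_j$ record everything in the window: the marks, the three hidden variables and the two gap words. The $\zeta_j$ are independent under the signed law, with a common signed law $\rho$. On $\Xi$ we have $\rho=(1+\theta)^Q\lambda$, and the rest of $\rho$ has norm $O(\theta)$. By \eqref{eq:local}, the restriction of $y=\Phi(X,T)$ to $I_j$ is a function $w_j(\zeta_j)$, and $w_j$ extends $w$.

Given the $\zeta_j$, the remaining marks, hidden variables and gap words fall into independent groups, one per hole. Those outside $J$ belong to the group of the nearer end. The signed law of the $j$-th group depends only on $\zeta_j$ and $\zeta_{j+1}$. Together with $\zeta_j$ and $\zeta_{j+1}$, this group determines $y_i$ for each $i\in G_j$. Indeed, this is immediate from \eqref{eq:local} if $[i-3k,i+3k]$ meets no core. If it meets a core, then it lies inside the window of that core. Either the window has a marked site and all the data are recorded, or it has none and $y_i=X_i$. Let $H_j$ be the signed law of $y$ on $G_j$, given $\zeta_j$ and $\zeta_{j+1}$. This proves \eqref{eq:chain} and (c).

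A group contains the marks of at most $4L$ sites. So $H_j$ has norm at most $(1+2\theta)^{4L}$, and (a) follows because $y$ is admissible.

For (b), the terms with a marked site contribute $O(\theta)$. The term without one has weight at least $1$. In it, $X_{G_j}=g$ implies $y_{G_j}=g$, because a fitting word creates no faulty end. To obtain $X_{G_j}=g$, first prescribe the words on the blocks inside $G_j$, and a compatible word on an adjacent auxiliary block. Then prescribe the gap words. By (S1), (S2) and $|G_j|\le3L$, this has conditional probability at least some constant $2\varepsilon>0$.

If $s=0$, take $H_0:=\nu_J$. The same bounds hold, since $\Proba(X_J=g)=\mu(g)>0$ for admissible $g$ and $|J|\le3L$.
\end{proof}

\subsection{Sampling}
\label{sec:sampling}

\begin{proof}[Proof of theorem \ref{thm:general}]
Split $U$ into the labels $V$ and independent auxiliary randomness. Construct $F$ and the windows from $V$, and output $c$ on $F^+$. In each component, treat the cores $I_j$ independently, as follows.
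\begin{enumerate}
\item Draw a word $v_j$ from the image of $\rho$ under $w_j$, and output it on $I_j$. This image has mass $1$, is supported on admissible words and is within $O(\theta)$ of $\mu$. For small $\theta$ it is therefore a probability measure, bounded below on the admissible words of length $\ell$.
\item Let $\rho_j$ and $\lambda_j$ be the restrictions of $\rho$ and $\lambda$ to $w_j^{-1}(v_j)$, normalised to mass $1$. Then $\|\rho_j-\lambda_j\|=O(\theta)$. Draw $\xi_j$ from $\lambda_j$ and set $\tau_j:=\delta_{\xi_j}+\rho_j-\lambda_j$.
\item As $\|\tau_j-\delta_{\xi_j}\|=O(\theta)$, we have $\sum_\zeta|\tau_j(\zeta)|\,\|\delta_\zeta-\tau_j\|^2=O(\theta)$. Apply lemma \ref{lem:pair} to \eqref{eq:diag} and draw the resulting pair $(\phi_j,\psi_j)$.
\end{enumerate}
Both $\phi_j$ and $\psi_j$ are signed measures of mass $1$ on $w_j^{-1}(v_j)$, within $O(\sqrt\theta)$ of $\delta_{\xi_j}$. Since $\diag$ is linear and $\Expect[\tau_j|v_j]=\rho_j$, we get
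\begin{equation}\label{eq:recover}
	\Expect[\phi_j\otimes\psi_j\,|\,v_j]=\diag\rho_j\,.
\end{equation}

Let $\psi_0$ and $\phi_{s+1}$ be the point masses at the dummy arguments. Now fill the holes independently, drawing the word on $G_j$ from
\begin{equation}\label{eq:fill}
	g\mapsto\sum_{\zeta,\zeta'}\psi_j(\zeta)\,H_j(g|\zeta,\zeta')\,\phi_{j+1}(\zeta')\,.
\end{equation}
By proposition \ref{prop:chain}(a) this has mass $1$ and vanishes unless $g$ fits. By (a) and (b) it is at least $\varepsilon-O(\sqrt\theta)$ if $g$ fits. Fix $m$ so large that all the above smallness conditions hold and this bound is positive. Then \eqref{eq:fill} is a probability measure.

The product of \eqref{eq:fill} over the holes of $J$ is linear in each of the independent tensors $\phi_j\otimes\psi_j$. Take its expectation with \eqref{eq:recover} and multiply by the probabilities of the $v_j$. The result is \eqref{eq:chain}. Thus, given $V$, the output on $J$ has law $\nu_J$, independently for different $J$. By lemma \ref{lem:cancel} the output has conditional law $\nu^F$, and its unconditional law is that of $X$.

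Finally, let each core and hole take its randomness from its leftmost site. Holes have bounded length, and each one consults only the adjacent cores. By lemma \ref{lem:net} and proposition \ref{prop:chain}(c), the rule has the form \eqref{eq:generated}.
\end{proof}

\subsection{Markov chains}
\label{sec:markov}

\begin{proof}[Proof of theorem \ref{thm:markov}]
Let the chain be $k$-dependent, with transition matrix $P$. Admissible words have positive probability. Take $\ell:=1$, $\Xi:=\Sigma$, $\lambda:=\mu$, the identity for $w$, and
\begin{equation*}
	K_n(g|a,b):=\frac{\mu(agb)}{\mu(a)\mu(b)}\,.
\end{equation*}
Letters separated by gaps of length at least $k$ are independent. Given them, the gaps are independent bridges with laws $K_n$. This is (S1), and (S2) is clear. By theorem \ref{thm:general} the chain is locally generated.

By \eqref{eq:dependence} all rows of $P^{k+1}$ are equal. So $P$ has the simple eigenvalue $1$, its other eigenvalues vanish, and its trace is $1$. Hence $P(a,a)>0$ for some state $a$. The constant sequence $c\equiv a$ lies in $\Omega$, and for this $c$ the rule \eqref{eq:generated} is a block factor.
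\end{proof}

\section{The Mallows case}
\label{sec:mallows}

We prove theorem \ref{thm:mallows} by showing that long words act almost as matrices of rank one. For representations of finitely dependent processes by operators, see de Valk \cite{deValk} and \cite{HL}.

Matrices are indexed by a countable set. Column vectors carry the supremum norm and row vectors the $\ell^1$-norm. The column of ones is $\One$. Let $\|A\|$ be the supremum of the norms of the rows of $A$. The \emph{nuclear norm} $\|A\|_*\ge\|A\|$ is the infimum of $\sum_i\|f_i\|\|g_i\|$ over all representations $A=\sum_if_ig_i$ by columns $f_i$ and rows $g_i$. For matrices indexed by letters and a word $x$ we write $A_x:=A_{x_1}\dotsm A_{x_n}$.

\subsection{A matrix criterion for splitting}

\begin{Prop}\label{prop:criterion}
Let $X$ be $k$-dependent, with all admissible words of positive probability. Suppose that $\mu(x)=\pi A_x\One$ for all words $x$, where $\pi$ is a probability row vector. Suppose that there is a constant $C$ such that
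\begin{itemize}
\item[(i)] $\|A_x\|\le C\mu(x)$ for admissible $x$,
\item[(ii)] $\mu(x)\mu(y)\le C\mu(xy)$ for admissible $xy$,
\item[(iii)] the nuclear distance of $A_x/\mu(x)$ from the matrices of rank one tends to $0$ as $n\to\infty$, uniformly over admissible $x\in\Sigma^n$.
\end{itemize}
Then $X$ splits.
\end{Prop}

\begin{proof}
Let $v$ be admissible of length $\ell$ and $N:=A_v/\mu(v)$. Then $\pi N\One=1$ and $\|N\|\le C$. Set $D:=N-(N\One)(\pi N)$, so that $\pi D=0$ and $D\One=0$. A matrix $N_0$ of rank one satisfies $(N_0\One)(\pi N_0)=(\pi N_0\One)N_0$. Comparing $N$ with the $N_0$ given by (iii) shows that $\|D\|_*\to0$ uniformly as $\ell\to\infty$.

Given $\delta\in(0,1)$, fix $\ell$ such that always $\|D\|_*<\delta^2/4$. In a representation $D=\sum_if_ig_i$ replace $f_i$ by $f_i-(\pi f_i)\One$ and $g_i$ by $g_i-(g_i\One)\pi$. This keeps the sum and at most doubles each norm. Lemma \ref{lem:pair} now gives a random column $\phi$ and row $\psi$ with
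\begin{equation}\label{eq:faces}
	\Expect[\phi\psi]=N\,,\qquad\pi\phi=\psi\One=1\,,\qquad
	\|\phi-N\One\|\le\delta\,,\qquad\|\psi-\pi N\|\le\delta\,.
\end{equation}
Let $\lambda$ be the law of $\xi:=(v,\phi,\psi)$, with $v$ drawn from $\mu$, and let $w(\xi):=v$.

Fix $\xi=(v,\phi,\psi)$, $\xi'=(v',\phi',\psi')$ and $n\ge k$. Let $\mathcal G$ be the set of $g\in\Sigma^n$ with $vgv'$ admissible. By \eqref{eq:dependence}, $\kappa(g):=\mu(vgv')/(\mu(v)\mu(v'))$ is a probability measure on $\mathcal G$. Set
\begin{equation}\label{eq:kernel}
	E:=\One\pi-\sum_{g\in\mathcal G}A_g\,,\qquad
	K_n(g|\xi,\xi'):=\psi\bigl(A_g+\kappa(g)E\bigr)\phi'\quad\text{for }g\in\mathcal G\,,
\end{equation}
and $K_n:=0$ outside $\mathcal G$. The mass of $K_n$ is $(\psi\One)(\pi\phi')=1$. By (i) and \eqref{eq:faces} we have $\psi A_g\phi'=\kappa(g)+O(\delta\mu(g))$, and (ii) gives $\mu(g)\le C^2\kappa(g)$. Hence $\psi E\phi'=O(\delta)$ and $K_n(g|\xi,\xi')=\kappa(g)(1+O(\delta))$, with constants depending only on $C$. For small $\delta$ we get $K_n\ge\kappa/2$. So $K_n$ is a probability kernel satisfying (S2).

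The procedure in (S1) only produces admissible words. By \eqref{eq:faces}, it produces an admissible $v_1g_1\dotsm g_{s-1}v_s$ with probability
\begin{equation}\label{eq:expand}
	\pi A_{v_1}\bigl(A_{g_1}+\kappa_1(g_1)E_1\bigr)A_{v_2}\dotsm\bigl(A_{g_{s-1}}+\kappa_{s-1}(g_{s-1})E_{s-1}\bigr)A_{v_s}\One\,.
\end{equation}
If $x$ ends in $v_j$ and $y$ starts with $v_{j+1}$, then \eqref{eq:dependence} gives
\begin{equation*}
	\pi A_xE_jA_y\One=\mu(x)\mu(y)-\sum_{g\in\mathcal G_j}\mu(xgy)=0\,.
\end{equation*}
Multiply out \eqref{eq:expand} and consider a term containing some $E_j$. Expand all its other factors $E_i$ by \eqref{eq:kernel}. Each summand then has a scalar factor $\pi A_xE_jA_y\One$, so the term vanishes. What remains is $\mu(v_1g_1\dotsm v_s)$, which proves (S1).
\end{proof}

\subsection{Letters of height zero}

We return to the notation of section \ref{sec:primer}, with $u:=t/(1-t)<2/3$. Letters of height $0$ play the role of the regeneration points of \cite{HHL}: if $h_p=0$, then $h$ is valid iff its restrictions to $[1,p]$ and $[p,n]$ are valid.

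Fix a proper $x\in\Sigma^n$. For $i\le j$ let $Z(i,j)$ be the total weight of the valid heights on $x_i\dotsm x_j$ with $h_i=h_j=0$. For $i<j$ let $e(i,j)$ be the part of it with no zero strictly between $i$ and $j$. Then $e(j-1,j)=1$, $e(i,j)\le u^{j-i-1}$, $Z(i,i)=1$ and
\begin{equation}\label{eq:renewal}
	Z(i,j)=\sum_{i\le p<j}Z(i,p)\,e(p,j)\qquad\text{for }i<j\,.
\end{equation}
Padding with zeros shows that $Z(i,j)$ does not decrease when the interval grows. Write $Z_x:=Z(1,n)$. Decomposing at the first and the last zero gives
\begin{equation}\label{eq:compare}
	1\le Z_x\le W(x)\le(1-u)^{-2}Z_x+u^n\le10Z_x\,.
\end{equation}

\begin{Lem}\label{lem:mixing}
There are numbers $\beta(d)\to0$, independent of $x$, such that for $1\le i\le j\le n$
\begin{equation}\label{eq:mixing}
	\left|\frac{Z(i,j)}{Z_x}-\frac{Z(i,n)}{Z_x}\,\frac{Z(1,j)}{Z_x}\right|\le\beta(j-i)\le1\,.
\end{equation}
\end{Lem}

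\begin{proof}
Let each $j\ge2$ independently point to a site $p<j$, with probability $Z(1,p)e(p,j)/Z(1,j)$. By \eqref{eq:renewal}, the path of pointers from $j$ visits $i$ with probability $Z(1,i)Z(i,j)/Z(1,j)$. As $Z(1,j)\le3Z(1,j-1)$, a pointer has length greater than $s\ge1$ with probability at most $\alpha_s:=\min\{2/3,3u^s\}$.

Dominate the lengths by i.i.d.\ variables $(\Lambda_j)_{j\in\Z}$ with $\Proba(\Lambda_j>s)=\alpha_s$. Call $p$ a \emph{cut} iff $\Lambda_{p+s}\le s$ for all $s\ge1$. This has probability $\prod_s(1-\alpha_s)>0$. By ergodicity, the probability $\beta(d)$ that $[0,d]$ contains no cut tends to $0$.

No pointer jumps over a cut. So if $[i,j]$ contains one, then the paths from $j$ and from $n$ meet there, and either both or neither visit $i$. Hence
\begin{equation*}
	Z(1,i)\left|\frac{Z(i,j)}{Z(1,j)}-\frac{Z(i,n)}{Z_x}\right|\le\beta(j-i)\,.
\end{equation*}
Multiply by $Z(1,j)/(Z(1,i)Z_x)\le1$.
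\end{proof}

\subsection{Verifying the criterion}

\begin{proof}[Proof of theorem \ref{thm:mallows}]
We check validity from left to right. In a word with valid heights, call a letter \emph{open} iff no letter to its right is strictly lower. The \emph{state} of the word records, for each level $m\ge1$, the set of colours of the open letters of height $m$ and the colour of the last of them. At level $0$ it records only the last colour. Each level has at most $\Gamma:=q2^q$ possible records, so the set $\mathcal S$ of states is countable.

Appending a letter $a$ of height $m$ keeps the heights valid iff two conditions hold. First, $a$ is absent from all levels above $m$. Second, $a$ differs from the last colour of the highest non-empty level not above $m$, if there is one. In that case the levels above $m$ are erased and $a$ is entered at level $m$. Let $M_a(s,s')$ be the sum of $t^m$ over the heights $m$ at which $a$ leads validly from $s$ to $s'$. Validity passes to suffixes. So every row sum of $M_x$ is at most $W(x)$, with equality for the empty state $\emptyset$.

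Index $A_a$ by $\N_0\times\mathcal S$ and let it be block diagonal, with $z$-th block $\gamma t^zM_a$. Let $\pi(z,\emptyset):=(1-t)t^z$, and $\pi:=0$ elsewhere. By lemma \ref{lem:heights} we have $\pi A_x\One=\mu(x)$. For proper $x\in\Sigma^n$, \eqref{eq:heights} and \eqref{eq:compare} give
\begin{equation}\label{eq:size}
	\|A_x\|\le\gamma^nW(x)\le2\mu(x)\,,\qquad
	\tfrac12\gamma^nZ_x\le\mu(x)\le10\gamma^nZ_x\,.
\end{equation}
The first bound is (i). The second implies (ii), because $Z_{xy}\ge Z_xZ_y$ for proper $xy$.

It remains to prove (iii). After a letter of height $0$ the state depends only on the colour of that letter. Decomposing at the first zero $i$ and the last zero $j$ yields
\begin{equation}\label{eq:decompose}
	M_x=\sum_{i\le j}Z(i,j)\,f_ig_j+M'_x\,,\qquad\|f_i\|\le u^{i-1}\,,\qquad\|g_j\|\le u^{n-j}\,.
\end{equation}
Here the column $f_i$ collects the weights up to the first zero, and the row $g_j$ those after the last zero. The matrix $M'_x$ collects the heights without a zero.

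Fix heights with minimum $m\ge1$. If they are valid from a state $s$, then the final state depends only on the levels $0,\dotsc,m$ of $s$. Grouping the initial states by these levels shows that the corresponding $0$-$1$ matrix has nuclear norm at most $\Gamma^{m+1}$. The heights with minimum $m$ have total weight at most $u^{mn}$. Therefore
\begin{equation*}
	\|M'_x\|_*\le\sum_{m\ge1}\Gamma^{m+1}u^{mn}\xrightarrow[n\to\infty]{}0\,.
\end{equation*}

Set $f:=\sum_if_iZ(i,n)/Z_x$ and $g:=\sum_jg_jZ(1,j)/Z_x$. Both have norm at most $3$. Put $\beta(d):=1$ for $d<0$. Lemma \ref{lem:mixing} and \eqref{eq:decompose} give
\begin{equation*}
	\|M_x/Z_x-fg\|_*\le\|M'_x\|_*+\sum_{i,j\ge0}u^{i+j}\beta(n-1-i-j)\,.
\end{equation*}
By dominated convergence this tends to $0$, uniformly in $x$. In particular $\|M_x/Z_x\|_*\le10$ for large $n$. The blocks $z\ge1$ of $A_x/(\gamma^nZ_x)$ then have total nuclear norm at most $10\sum_{z\ge1}t^{zn}$, which also tends to $0$. Together with \eqref{eq:size} this proves (iii). Apply theorem \ref{thm:HHL} and proposition \ref{prop:criterion} with $k=1$.
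\end{proof}

\begin{thebibliography}{99}

\bibitem{AGK} J.~Aaronson, D.~Gilat and M.~Keane. On the structure of $1$-dependent Markov chains. \emph{J. Theoret. Probab.} 5 (1992), 545--561.

\bibitem{AGKV} J.~Aaronson, D.~Gilat, M.~Keane and V.~de Valk. An algebraic construction of a class of one-dependent processes. \emph{Ann. Probab.} 17 (1989), 128--143.

\bibitem{AP} P.~Antal and A.~Pisztora. On the chemical distance for supercritical Bernoulli percolation. \emph{Ann. Probab.} 24 (1996), 1036--1048.

\bibitem{BGM} R.~M.~Burton, M.~Goulet and R.~Meester. On $1$-dependent processes and $k$-block factors. \emph{Ann. Probab.} 21 (1993), 2157--2168.

\bibitem{FLS} M.~Flin, L.~Li and J.~Suomela. Quantum advantage for distributed symmetry breaking. arXiv:2609.26788, 2026.

\bibitem{Hol17} A.~E.~Holroyd. One-dependent coloring by finitary factors. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 53 (2017), 753--765.

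\bibitem{Hol23} A.~E.~Holroyd. Symmetrization for finitely dependent colouring. arXiv:2305.13980, 2023.

\bibitem{HHL} A.~E.~Holroyd, T.~Hutchcroft and A.~Levy. Mallows permutations and finite dependence. \emph{Ann. Probab.} 48 (2020), 343--379.

\bibitem{HL} A.~E.~Holroyd and T.~M.~Liggett. Finitely dependent coloring. \emph{Forum Math. Pi} 4 (2016), e9.

\bibitem{HSW} A.~E.~Holroyd, O.~Schramm and D.~B.~Wilson. Finitary coloring. \emph{Ann. Probab.} 45 (2017), 2867--2898.

\bibitem{IL} I.~A.~Ibragimov and Yu.~V.~Linnik. \emph{Independent and stationarily connected variables} (in Russian). Nauka, Moscow, 1965.

\bibitem{LSS} T.~M.~Liggett, R.~H.~Schonmann and A.~M.~Stacey. Domination by product measures. \emph{Ann. Probab.} 25 (1997), 71--95.

\bibitem{Matus} F.~Mat\'u\v s. On two-block-factor sequences and one-dependence. \emph{Proc. Amer. Math. Soc.} 124 (1996), 1237--1242.

\bibitem{Russo} L.~Russo. An approximate zero-one law. \emph{Z. Wahrsch. Verw. Gebiete} 61 (1982), 129--139.

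\bibitem{Shearer} J.~B.~Shearer. On a problem of Spencer. \emph{Combinatorica} 5 (1985), 241--245.

\bibitem{Spinka} Y.~Spinka. Finitely dependent processes are finitary. \emph{Ann. Probab.} 48 (2020), 2088--2117.

\bibitem{Temmel} C.~Temmel. Shearer's measure and stochastic domination of product measures. \emph{J. Theoret. Probab.} 27 (2014), 22--40.

\bibitem{deValk} V.~de Valk. Hilbert space representations of $m$-dependent processes. \emph{Ann. Probab.} 21 (1993), 1550--1570.

\end{thebibliography}

\end{document}
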